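\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hh}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Sh}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Div}{div}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Energy Balance for Compressible Euler]{Regularity and Energy Balance for the Compressible Euler Equations with Shocks}
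\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a condition of Onsager type under which a bounded weak solution of the isentropic Euler system conserves energy except at shocks: the energy defect is exactly the Rankine--Hugoniot measure on a rectifiable shock set. The condition concerns spatial three-point increments of the velocity and has the optimal exponent $1/3$. It allows vacuum and requires no regularity of the density and none in time.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the energy balance for weak solutions of the \emph{compressible isentropic Euler equations}
\begin{equation}\label{euler}
\begin{aligned}
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p(\rho)&=0,\\
\partial_t\rho+\Div(\rho u)&=0
\end{aligned}
\end{equation}
on $\Omega=(0,T)\times\T^d$, $d\ge1$. The density satisfies $0\le\rho\le\overline\rho$. We assume throughout that $p\in C[0,\infty)\cap C^2(0,\infty)$ and that, for some $\gamma\ge1$,
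\begin{equation}\label{pressure}
C^{-1}r^\gamma\le p(r)\le Cr^\gamma,\qquad 0\le p''(r)\le Cr^{\gamma-2}\qquad(0<r\le\overline\rho).
\end{equation}
All polytropic laws and the isothermal law are included. The \emph{energy defect} is the distribution
\[
D=-\partial_tE-\Div\big[(E+p(\rho))u\big],\qquad E=\tfrac12\rho|u|^2+P(\rho),\qquad P(\rho)=\rho\int_1^\rho\frac{p(r)}{r^2}\,dr.
\]

Smooth solutions have $D=0$. For incompressible flow, Onsager~\cite{On} predicted that conservation persists above the regularity exponent $1/3$, and this was proved in~\cite{Ey,CET,CCFS}. The compressible counterpart is due to Feireisl, Gwiazda, \'Swierczewska-Gwiazda and Wiedemann~\cite[Theorem 4.1]{FGSW}. For a $C^2$ pressure (with $p'(0)=0$ if there is vacuum) they show $D=0$ provided
\begin{equation}\label{old}
u\in B_3^{\alpha,\infty}(\Omega),\qquad \rho,\rho u\in B_3^{\beta,\infty}(\Omega),\qquad \min\{2\alpha+\beta,\alpha+2\beta\}>1.
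\end{equation}
They also obtain $D=0$ when $\rho$ and $u$ are both continuous and of bounded variation in space~\cite[Theorem 4.3]{FGSW}. Later work treats $1<\gamma<2$ near vacuum under additional hypotheses~\cite{ADSW,NNT}, unbounded densities~\cite{WYY}, and other systems~\cite{DE,BGSTW}, always assuming some regularity of the density. Below the exponent $1/3$, Mao and Qu~\cite{MQ} have constructed H\"older continuous solutions that do not conserve energy.

A criterion for $D=0$ must exclude shocks, which are the typical singularities of~\eqref{euler}. We therefore ask \emph{how much regularity guarantees that shocks account for the whole defect}. For solutions in $BV(\Omega)$ without vacuum this follows from Vol'pert's chain rule~\cite{Vo}. The closest recent work is that of Inversi~\cite{In2} on fine properties of the defect measure of~\eqref{euler} at shock-type discontinuities; see~\cite{DIN,In1} for incompressible flows with traces or with measure derivatives. For the eikonal equation, a concentration result under fractional regularity was proved by Lamy and Marconi~\cite{LM}.

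Our answer is stated in terms of the longitudinal increments
\[
\delta_hu(t,x)=\big(u(t,x+h)-u(t,x)\big)\cdot h/|h|.
\]
Instead of the cube of one increment we use two increments in opposite directions, and require
\begin{equation}\label{H}
\int_\Omega\int_{|h|<1}\frac{|\delta_hu|^2\,|\delta_{-h}u|}{|h|^{d+1}}\,dh\,dx\,dt<\infty.
\end{equation}
This has Onsager's scaling, but the integrand vanishes for a planar jump. Among bounded velocities, \eqref{H} holds for those with spatial Besov regularity $\alpha>1/3$, for those of bounded deformation, and for sums of the two. It also holds if only the positive part of $\delta_hu$ obeys the Besov bound.

Theorem~\ref{main}, our main result, says that for every bounded solution satisfying~\eqref{H} the shock set is rectifiable and $D$ is the Rankine--Hugoniot measure on it. Thus energy is conserved if and only if the shock set is negligible. Moreover, a one-sided Onsager condition implies the local energy inequality (Corollary~\ref{cor}). As a first step we show in Theorem~\ref{density} that the equations transfer critical regularity from the velocity to the density.

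The proof starts from the mollification strategy of~\cite{CET,FGSW}, with the density-weighted velocity used in~\cite{LS,DE}. For the density estimate we test the momentum equation with a field built from $\rho$, in the spirit of Lions~\cite{Li}, and obtain coercivity by interpolating along the heat semigroup as in~\cite{BE}. The blow-up scheme is modelled on that of De Lellis, Otto and Westdickenberg~\cite{DOW} for scalar laws. The use of three-point moduli to accommodate jumps goes back to Chentsov~\cite{Ch} and Skorokhod~\cite{Sk} in probability.

\section{Besov Spaces and the Three-Point Condition}

Functions on $\T^d$ are regarded as periodic functions on $\R^d$, and convolutions act in $x$ only. We write $\|\cdot\|_3$ for the norm of $L^3(\Omega)$. Let $\B^\alpha$ be the space of $w\in L^3(\Omega)$ with $\|w(\cdot,\cdot+h)-w\|_3\le C|h|^\alpha$. It contains both $B_3^{\alpha,\infty}(\Omega)$ and $L^3(0,T;B_3^{\alpha,\infty}(\T^d))$.

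Let $\chi(x)=c\exp(-\sqrt{1+|x|^2})$ have integral one, and set $\chi^\ep=\ep^{-d}\chi(\cdot/\ep)$ and $w^\ep=\chi^\ep*w$. Then
\begin{equation}\label{kernel}
|\nabla^k\chi^\ep|\le C_k\ep^{-k}\chi^\ep,\qquad \chi^\ep(x)\le e^{|x-y|/\ep}\chi^\ep(y),\qquad \chi^\ep\le R^d\chi^{R\ep}\quad(R\ge1).
\end{equation}
Fix $q=3+1/d$. Suppressing the time variable, define
\begin{gather*}
O_\ep(x)=\int\chi^\ep(x-y)|u(y)-u^\ep(x)|\,dy,\qquad U_\ep(x)^q=\int\chi^\ep(x-y)|u(y)-u^\ep(x)|^q\,dy,\\
F_\ep(x)=\ep^{-2d}\int_{|y|<\ep}\int_{|h|<2\ep}|\delta_hu(x+y)|\,dh\,dy.
\end{gather*}
We have $O_\ep\le2\chi^\ep*|u-c|$ for every constant $c$. Together with~\eqref{kernel} this gives
\begin{equation}\label{Obasic}
O_\ep(x)\le2e^{|x-y|/\ep}O_\ep(y),\qquad O_\ep\le2R^dO_{R\ep},\qquad |u^{\ep/2}-u^\ep|+\ep|\nabla u^\ep|\le CO_\ep.
\end{equation}

\begin{lemma}\label{osc}
Let $u\in L^3(\Omega)$. Then $u\in\B^{1/3}$ if and only if $\|O_\ep\|_3\le C\ep^{1/3}$ for all $\ep>0$. In that case also $\|U_\ep\|_3\le C\ep^{1/3}$.
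\end{lemma}

\begin{proof}
The bound on $O_\ep$ follows from $u\in\B^{1/3}$ by Minkowski's inequality. Conversely, \eqref{Obasic} yields
\[
|u(x+h)-u^\ep(x)|\le C\sum_{k\ge0}O_{2^{-k}\ep}(x+h)+C\Big(1+\frac{|h|}\ep\Big)\int_0^1O_\ep(x+\tau h)\,d\tau.
\]
Taking $h=0$ and $|h|=\ep$ gives $u\in\B^{1/3}$. Now multiply one of the terms on the right by $\chi^\ep(h)^{1/q}$ and call the result $g(h)$. Let $\ell=2^{-k}\ep$, with $k=0$ for the last term. Since $g$ changes by a bounded factor on balls of radius $\ell$, we have $\|g\|_{L^\infty}\le C\ell^{-d/3}\|g\|_{L^3}$. As $d(1-3/q)=1/q$, it follows that $\|g\|_{L^q}^3\le C\ell^{-1/q}\|g\|_{L^3}^3$. The integral of the right hand side over $\Omega$ is at most $C(\ep/\ell)^{1/q}\ell$. Summing the cube roots over $k$ bounds $\|U_\ep\|_3$.
\end{proof}

The next inequality is an elementary substitute for Korn's.

\begin{lemma}\label{korn}
For $R\ge2$ we have $O_\ep\le C_RF_{R\ep}+CR^{-1}O_{R\ep}$, with $C$ independent of $R$.
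\end{lemma}

\begin{proof}
We may take $x=0$ and $R\ep=1$. Let $B$ be the unit ball. The function
\[
y\mapsto\int_B\big((u(y)-u(y'))\cdot(y-y')\big)\,y'\,dy'
\]
is a fixed nonzero multiple of $u(y)$ plus an affine function. Hence $\int_B|u-\ell|\le CF_1$ for some affine $\ell$, and consequently $|\nabla\ell|+|\ell(0)-u^1(0)|\le C(F_1+O_1)$. Insert this into $O_\ep\le2\int\chi^\ep|u-\ell(0)|$, using $\int\chi^\ep|y|\,dy\le C/R$ on $B$ and $\chi^\ep\le CR^{-1}\chi$ outside $B$.
\end{proof}

Let now $v:\R^d\to\R^d$ satisfy $|v|\le M$. A continuous function $\Phi(e,a,b)$ on $S^{d-1}\times[-M,M]^2$ is called \emph{admissible} if it vanishes for $a=b$ and is Lipschitz in $(a,b)$ with $|\partial_a\Phi|+|\partial_b\Phi|\le C_\Phi|a-b|^2$. With $e=h/|h|$, define the measures
\begin{align*}
\mu^\Phi_\ep[v]&=\Big(\ep^{-d-1}\int_{|h|<\ep}\Phi\big(e,v(x)\cdot e,v(x+h)\cdot e\big)\,dh\Big)dx,\\
\lambda_\ep[v]&=\Big(\int_{|h|<\ep}|\delta_hv|^2|\delta_{-h}v|\,|h|^{-d-1}dh\Big)dx.
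\end{align*}
We omit the superscript if $\Phi=|a-b|^3$. In $\mu^\Phi_\ep$ the scale $\ep$ is always dyadic, that is, a power of $2$. By $A(\ep)$ we denote the closed $\ep$-neighbourhood of a set $A$ in the space variable.

\begin{lemma}\label{measures}
Let $\lambda_1[v]$ be locally finite. As $\ep\to0$, the measures $\mu_\ep^\Phi$ converge weakly to a Radon measure $\mu^\Phi$ with $|\mu^\Phi|\le C_\Phi\mu$. For compact $A$, dyadic $\ep'\le\ep\le1$, and Lipschitz $\phi$ supported in $A$,
\begin{gather}
\mu_{\ep'}(A)\le\mu_\ep(A(\ep))+C\lambda_\ep(A(2\ep)),\qquad \mu_\ep(A)\le\mu(A(\ep))+C\lambda_\ep(A(2\ep)),\label{scales}\\
|\mu^\Phi_\ep(\phi)-\mu^\Phi(\phi)|\le CC_\Phi\Big(\|\phi\|_\infty\lambda_\ep(A(\ep))+\ep\|\nabla\phi\|_\infty\sup_{\ell\le\ep}\mu_\ell(A(\ep))\Big).\label{rate}
\end{gather}
\end{lemma}

\begin{proof}
We first note that
\[
|\Phi(e,a,c)-\Phi(e,a,b)-\Phi(e,b,c)|\le CC_\Phi|a-b|\,|b-c|\,(|a-b|+|b-c|).
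\]
Indeed, if $|b-c|\le|a-b|$, the first two terms differ by at most $4C_\Phi|a-b|^2|b-c|$ and the third is bounded by $C_\Phi|b-c|^3$. The other case is symmetric. Apply this to the values of $v\cdot e$ at $x$, $x+h$, $x+2h$. For bounded $\phi$ supported in $A$ we obtain
\[
\mu^\Phi_{2\ell}(\phi)=\ell^{-d-1}\int\!\!\int_{|h|<\ell}\frac{\phi(x)+\phi(x-h)}2\,\Phi\big(e,v(x)\cdot e,v(x+h)\cdot e\big)\,dh\,dx+\mathrm{err}_\ell,
\]
where
\[
|\mathrm{err}_\ell|\le CC_\Phi\|\phi\|_\infty\,\ell^{-d-1}\int_{A(\ell)}\int_{|h|<\ell}|\delta_hv|^2|\delta_{-h}v|\,dh\,dx.
\]
The sum of $\ell^{-d-1}$ over dyadic $\ell>|h|$ is at most $C|h|^{-d-1}$, so the errors add up to a multiple of $\lambda_\ep$. Iterating with indicator functions gives the first inequality in~\eqref{scales}, and also the same inequality with $\mu_\ep$ and $\mu_{\ep'}$ interchanged. For Lipschitz $\phi$, summation gives convergence and~\eqref{rate}. The second inequality in~\eqref{scales} follows as $\ep'\to0$.
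\end{proof}

For bounded $u$ on $\Omega$ we apply these constructions at each time and integrate, so that $\mu^\Phi=dt\otimes\mu^\Phi[u(t)]$. Condition~\eqref{H} reads $\lambda_1(\Omega)<\infty$, and Lemma~\ref{measures} remains valid on $\Omega$. By H\"older's inequality,
\begin{equation}\label{Fmu}
\|F_\ep\|_{L^3(A)}^3\le C\ep\,\mu_{2\ep}(A(\ep)).
\end{equation}

\begin{proposition}\label{embedding}
If $u\in L^\infty(\Omega)$ satisfies~\eqref{H}, then $u\in\B^{1/3}$. Moreover, along dyadic $\ep$,
\begin{equation}\label{small}
\lim_{\tau\to0}\limsup_{\ep\to0}\ \ep^{-1}\|\min\{F_\ep,\tau\}\|_3^3=0.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{scales}, $\mu_\ep(\Omega)$ is bounded. Thus Lemma~\ref{korn} and~\eqref{Fmu} show that $a_\ep=\ep^{-1/3}\|O_\ep\|_3$ satisfies $a_\ep\le C_R+CR^{-2/3}a_{R\ep}$ for dyadic $\ep,R$. Choosing $R$ large and iterating, we find that $a_\ep$ is bounded, and Lemma~\ref{osc} applies.

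Next let $\Phi_\kappa=\min\{|a-b|,\kappa\}^3$, which is admissible uniformly in $\kappa>0$. By~\eqref{rate} with $\phi=1$ on $\T^d$, we have $\mu^{\Phi_\kappa}(\Omega)\le C\kappa^3/\ep+C\lambda_\ep(\Omega)$ for every dyadic $\ep\le1$. Hence $\mu^{\Phi_\kappa}(\Omega)\to0$ as $\kappa\to0$. The inequality $|\delta_hu|\le\min\{|\delta_hu|,\kappa\}+\kappa^{-2}|\delta_hu|^3$ gives a corresponding bound $F_\ep\le F'+F''$, and $\min\{F_\ep,\tau\}^3\le4(F')^3+4\tau^2F''$. So the upper limit in~\eqref{small} is at most $C\mu^{\Phi_\kappa}(\Omega)+C\tau^2\kappa^{-2}$. Let $\tau\to0$ and then $\kappa\to0$.
\end{proof}

To describe fields that satisfy~\eqref{H}, let $N_hu(x)$ be the distance of $u(x)\cdot e$ from the interval with endpoints $u(x\pm h)\cdot e$. For either choice of sign,
\begin{equation}\label{overshoot}
N_hu\le\min\{|\delta_hu|,|\delta_{-h}u|\},\qquad N_hu\le(\delta_hu)_\pm+(\delta_{-h}u)_\pm.
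\end{equation}

\begin{proposition}\label{examples}
A field $u\in L^\infty(\Omega)$ satisfies~\eqref{H} in each of the following cases:
\begin{enumerate}
\item $\|N_hu\|_3\le C|h|^\alpha$ for some $\alpha>1/3$;
\item $u\in L^1(0,T;BD(\T^d))$, that is, $\nabla u(t)+\nabla u(t)^T$ is a measure whose mass is integrable in $t$;
\item $u=v+w$, where $v$ is bounded and satisfies~\eqref{H}, and $w\in\B^\alpha$ with $\alpha>1/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\langle G\rangle_k=2^{k(d+1)}\int_\Omega\int_{|h|<2^{-k}}G$. Set $a=\delta_{-h}u(x)$ and $b=\delta_hu(x)$, so that $a+b=\delta_{2h}u(x-h)$. We must show that $g_k=\langle|a|b^2\rangle_k$ is summable.

(1) Since $|a|+|b|=|a+b|+2N_hu$, we have $(|a|+|b|)^3\le|a+b|^3+6(|a|+|b|)^2N_hu$. For $s_k=\langle|b|^3\rangle_k$ this gives
\[
s_k+3g_k\le s_{k-1}+Cs_k^{2/3}2^{-k(\alpha-1/3)}.
\]
Summation shows first that $s_k$ is bounded, and then that $\sum g_k<\infty$.

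(2) By mollification and Fatou's lemma, it suffices to prove a uniform bound for $u$ smooth in $x$. Let $|u|\le M$ and $X_h(x)=\int_0^{|h|}|e\cdot\nabla u(x+se)e|\,ds$, so that $|\delta_hu|\le\min\{X_h,2M\}$. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=6s1_{s\le4M}$. Then
\[
\Psi(X_{2h}(x-h))-\Psi(X_{-h}(x))-\Psi(X_h(x))\ge\int_0^{|a|}\!\int_0^{|b|}\Psi''(s+s')\,ds\,ds'\ge3|a|b^2.
\]
Thus $s_k=\langle\Psi(X_h)\rangle_k$ satisfies $2s_k+3g_k\le2s_{k-1}$. As $\Psi(s)\le48M^2s$, the number $s_0$ is controlled by the $L^1$ norm of the symmetric gradient.

(3) Expand $|a|b^2$. By H\"older's inequality and Proposition~\ref{embedding}, each term containing an increment of $w$ contributes at most $C2^{-k(\alpha-1/3)}$ to $g_k$.
\end{proof}

By a \emph{planar jump} we mean a field equal to $u^\pm$ on $\{\pm(x\cdot\nu-a)>0\}$, where $u^+\ne u^-$ and $|\nu|=1$.

\begin{lemma}\label{rigidity}
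Let $|v_n|\le M$ on $\R^d$, with $\lambda_1[v_n]$ locally finite and $\lambda_R[v_n](B_R)\to0$ for every $R$. Then a subsequence converges in $L^1_{loc}$ to a constant or a planar jump $v$, and along it $\mu^\Phi[v_n]\rightharpoonup\mu^\Phi[v]$.
\end{lemma}

\begin{proof}
On any ball $B$, Lemma~\ref{korn}, \eqref{scales} and~\eqref{Fmu} give $\|O_\ep\|_{L^1(B)}\le C_{R,B}\ep^{1/3}+C_B/R$ for small $\ep$, uniformly in $n$. By~\eqref{Obasic}, the mean of $|v_n-v_n^\ep|$ over $B_\ep(x)$ is at most $CO_\ep(x)$. Hence $v_n-v_n^\ep\to0$ in $L^1_{loc}$ uniformly in $n$, which gives compactness. By Fatou's lemma a limit $v$ satisfies
\begin{equation}\label{zero}
\delta_hv(x)\,\delta_{-h}v(x)=0\quad\text{for a.e. }(x,h).
\end{equation}
The convergence of the measures follows from~\eqref{rate}.

The compactness just proved also applies to $v(n\,\cdot)$. Let $v_\infty$ be a limit point. Taking $h=ny$ in~\eqref{zero}, we find for a.e.\ $x$ that
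\[
v(x)\cdot y\in\{v_\infty(y)\cdot y,\ v_\infty(-y)\cdot y\}\quad\text{for a.e. }y.
\]
Three distinct vectors have distinct scalar products with a.e.\ $y$. Hence $v$ takes at most two values.

Suppose there are two, and let $A$ be either level set. By~\eqref{zero}, $A$ contains almost every point of the open set $\{x:|A\cap(2x-A)|>0\}$. This open set contains the midpoint of any two, possibly equal, density points of $A$. It therefore coincides with the set of density points and is convex. Two disjoint nonempty open convex sets that fill $\R^d$ up to a null set are half-spaces.
\end{proof}

Let $v$ be a planar jump and $v_0$ its translate with $a=0$. Direct integration gives
\begin{equation}\label{planar}
\mu^\Phi[v]=\Big(\frac1{d+1}\int_{S^{d-1}}|e\cdot\nu|\,\Phi\big(e,v_0(-e)\cdot e,v_0(e)\cdot e\big)\,de\Big)\,\Hh^{d-1}\res\{x\cdot\nu=a\}.
\end{equation}
Let $\mathcal F$ be the countable family of products of $|a-b|^3$ with monomials in $(e,a,b)$. The ratios $d\mu^\Phi[v]/d\mu[v]$, $\Phi\in\mathcal F$, are the moments of a probability measure on the graph of $e\mapsto(v_0(-e)\cdot e,v_0(e)\cdot e)$. Its projection to the sphere has a density that is positive almost everywhere. So these ratios determine $v_0(e)\cdot e$ for a.e.\ $e$, and hence \emph{they determine the planar jump up to translation}.

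\section{An Onsager-type Statement without Regularity of the Density}

In this section the velocity need not be bounded. We set $\theta=(3\gamma-1)/6$, so that $\theta\ge1/3$ and $\gamma=2\theta+1/3$. By~\eqref{pressure}, $p$ is strictly increasing, $p(r)/r$ is nondecreasing, and $p'(r)\le Cr^{\gamma-1}$ on $(0,\overline\rho]$.

\begin{theorem}\label{density}
Let $(\rho,u)$ solve~\eqref{euler} in the sense of distributions, with $0\le\rho\le\overline\rho$ and $u\in\B^{1/3}$. Then $\rho^\theta\in\B^{1/3}$ on compact subintervals of $(0,T)$, and $D$ is a Radon measure. If moreover $\|u(\cdot,\cdot+h)-u\|_3=o(|h|^{1/3})$, then $D=0$.
\end{theorem}

\begin{proof}
Put $m=\rho u$ and $f=\rho^\theta$. We may assume that the conserved total mass is positive. Choose $t_1<t_2$ at which $u(t_i)\in L^3(\T^d)$ and $(\rho,m)$ agrees with its weakly continuous representative. In this proof, norms are taken over $\Omega'=(t_1,t_2)\times\T^d$.

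\step{Oscillation of the density.} Define
\[
\omega(\ep)=\sup_{|h|\le\ep}\|f(\cdot,\cdot+h)-f\|_3,\quad V_\ep(x)^3=\iint\chi^\ep(x-y)\chi^\ep(x-y')|f(y)-f(y')|^3dy\,dy'.
\]
Since $\omega(R\ep)\le(1+R)\omega(\ep)$, we have $\|V_\ep\|_3\le C\omega(\ep)$.

For $a,b\ge0$, the quantity $|a^\theta-b^\theta|$ is comparable to $\max\{a,b\}^{\theta-1}|a-b|$. Its cube is thus comparable to $\Psi(|a-b|)$, where $\Psi(x)=x^3(b+x)^{3\theta-3}$. The quotient $\Psi(x)/x$ is nondecreasing and $\Psi(2x)\le C\Psi(x)$. Let $k$ be a probability measure and $x_0=\frac12\int|\rho-b|\,dk$. Integrating the inequality $\Psi(x)\ge\Psi(x_0)(x/x_0-1)$ yields
\begin{equation}\label{jensen}
\Big|\Big(\int\rho\,dk\Big)^\theta-b^\theta\Big|^3\le C\,\Psi\Big(\int|\rho-b|\,dk\Big)\le C\int|f-b^\theta|^3dk.
\end{equation}
Let now $k\le C\chi^\ep$ be a probability kernel and $r=k*\rho(x)$. Here and below, $\int k\,g$ stands for $\int k(x-y)g(y)\,dy$. Using~\eqref{jensen} with $b=\rho(x)$ and with $b=\rho(y)$, and then H\"older's inequality, we get
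\begin{equation}\label{dens}
\begin{gathered}
\|f-(k*\rho)^\theta\|_3\le C\omega(\ep),\qquad \int k\,|f-r^\theta|^3\le CV_\ep^3,\\
\int k\max\{\rho,r\}^{\gamma-2}|\rho-r|^2\le C\int k\max\{\rho,r\}^{1/3}|f-r^\theta|^2\le Cr^{1/3}V_\ep^2.
\end{gathered}
\end{equation}

\step{Regularization.} Set $\tilde u_\ep=m^\ep/\rho^\ep$ and $\tilde\Pi_\ep=(\rho u\otimes u)^\ep-\rho^\ep\tilde u_\ep\otimes\tilde u_\ep$. Then
\begin{equation}\label{reg}
\partial_t\rho^\ep+\Div(\rho^\ep\tilde u_\ep)=0,\qquad \rho^\ep(\partial_t+\tilde u_\ep\cdot\nabla)\tilde u_\ep+\nabla p(\rho)^\ep+\Div\tilde\Pi_\ep=0.
\end{equation}
For fixed $\ep$, the density $\rho^\ep$ is bounded away from zero. The functions $\rho^\ep$ and $m^\ep$ are smooth in $x$ and, together with their spatial derivatives, absolutely continuous in $t$. This justifies the chain rules below. For any constant $c$,
\[
\tilde u_\ep-c=\frac{(\rho(u-c))^\ep}{\rho^\ep},\qquad \tilde\Pi_\ep=(\rho(u-c)^{\otimes2})^\ep-\rho^\ep(\tilde u_\ep-c)^{\otimes2}.
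\]
Differentiating, choosing $c=u^\ep(x)$, and using~\eqref{kernel} and H\"older's inequality, we obtain
\begin{equation}\label{vel}
\begin{gathered}
|\tilde u_\ep-u^\ep|+\ep|\nabla\tilde u_\ep|\le C\min\{(\rho^\ep)^{-1}O_\ep,\ (\rho^\ep)^{-1/q}U_\ep\},\\
|\tilde\Pi_\ep|+\ep|\nabla\tilde\Pi_\ep|\le C(\rho^\ep)^{1-2/q}U_\ep^2.
\end{gathered}
\end{equation}

We also regularize with the kernel $\eta_\sigma$ of $e^{\sigma\Delta}$, which satisfies $\eta_\sigma\le C\chi^{\sqrt\sigma}$. Let $\rho_\sigma,m_\sigma,p_\sigma$ be the convolutions of $\rho,m,p(\rho)$ with $\eta_\sigma$. Let $v_\sigma=m_\sigma/\rho_\sigma$, and let $\Pi_\sigma$ be the corresponding stress. These fields satisfy the analogue of~\eqref{reg}. Below, $\kappa>0$ denotes an arbitrarily small exponent that may change from line to line. Since $\rho$ is bounded, H\"older's inequality with three factors gives
\begin{equation}\label{gauss}
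\int\Big(1+\frac{|x-y|}{\sqrt\sigma}\Big)^2\eta_\sigma\,\rho|u-c|^j\le C\rho_\sigma^{1-j/q-\kappa}U_{\sqrt\sigma}^j\qquad(0\le j\le3)
\end{equation}
for $c=u^{\sqrt\sigma}(x)$. Arguing as for~\eqref{vel}, we find for $i=1,2$ that
\begin{gather*}
|\nabla^i\rho_\sigma|\le C\sigma^{-i/2}\rho_\sigma^{1-\kappa},\qquad |\nabla^iv_\sigma|\le C\sigma^{-i/2}\rho_\sigma^{-1/q-\kappa}U_{\sqrt\sigma},\\
|\nabla^i\Pi_\sigma|\le C\sigma^{-i/2}\rho_\sigma^{1-2/q-\kappa}U_{\sqrt\sigma}^2.
\end{gather*}
Put $n_\sigma=\rho_\sigma\Div v_\sigma$. Taking the divergence of the equation for $v_\sigma$ yields
\begin{equation}\label{virial}
\nabla p_\sigma\cdot\nabla\log\rho_\sigma=\partial_tn_\sigma+\Div(n_\sigma v_\sigma)+\Delta p_\sigma+A_\sigma,
\end{equation}
where $A_\sigma=\rho_\sigma\nabla v_\sigma:\nabla v_\sigma^T+\rho_\sigma\Div(\rho_\sigma^{-1}\Div\Pi_\sigma)$. Because $q>3$,
\begin{equation}\label{Abound}
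\rho_\sigma^{1/3}|\nabla v_\sigma|\le C\sigma^{-1/2}U_{\sqrt\sigma},\qquad |A_\sigma|\le C\sigma^{-1}\rho_\sigma^{1/3}U_{\sqrt\sigma}^2.
\end{equation}

\step{Coercivity.} Let $s=\ep^2$ and $r=\rho_s$, and define
\[
\zeta=r^{-1}\big(\rho_{s/2}-r,\ \ep\nabla\rho_{s/2}\big),\qquad w_s=r^\theta|\zeta|,\qquad H=\int\eta_s\,\rho\log(\rho/r).
\]
The vector $r\zeta$ is the convolution of $\rho$ with a kernel of mean zero that is bounded by $C\eta_s$. Hence $|\zeta|\le Cr^{-1}\int\eta_s|\rho-r|\le C$. By~\eqref{jensen} with $b=r$ and~\eqref{dens}, $\|w_s\|_3\le C\omega(\ep)$. Conversely,
\begin{equation}\label{wcontrols}
|\rho_{s/2}^\theta-\rho_s^\theta|+\ep|\nabla\rho_{s/2}^\theta|\le Cw_s.
\end{equation}
This is clear where $\rho_{s/2}\ge r/2$. Elsewhere $w_s\ge r^\theta/2$, and we use the bound $\ep|\nabla\rho_{s/2}|\le C\rho_{s/2}^{2/3}r^{1/3}$, which follows from H\"older's inequality. Telescoping~\eqref{wcontrols} gives
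\begin{equation}\label{telescope}
\omega(\ep)\le C\sum_{k\ge0}\|w_{2^{-k}s}\|_3.
\end{equation}

For $0<s_0<s$ write $\I[g_\sigma]=\int_{s_0}^s\eta_{s-\sigma}*g_\sigma\,d\sigma$. From
\[
(\partial_\sigma-\Delta)(p_\sigma\log\rho_\sigma)=p_\sigma|\nabla\log\rho_\sigma|^2-2\nabla p_\sigma\cdot\nabla\log\rho_\sigma
\]
we deduce
\begin{equation}\label{coercive}
2\,\I[\nabla p_\sigma\cdot\nabla\log\rho_\sigma]\ge\eta_{s-s_0}*(p_{s_0}\log\rho_{s_0})-p_s\log r.
\end{equation}
Since $p_{s_0}\le C\rho_{s_0}$, the right hand side converges boundedly, as $s_0\to0$, to
\begin{equation}\label{pinsker}
\int\eta_s\,p(\rho)\log\frac\rho r\ \ge\ \frac{p(r)}rH\ \ge\ \frac{p(r)}{2r^2}\Big(\int\eta_s|\rho-r|\Big)^2\ \ge\ C^{-1}r^{1/3}w_s^2.
\end{equation}
Here we used the monotonicity of $p(r)/r$ and then Pinsker's inequality.

Let $\ep\le1$ and integrate~\eqref{virial} over $\Omega'\times(s_0,s)$. As $|n_\sigma|\le|\Div m_\sigma|+C\sigma^{-1/2}\rho_\sigma^{1/2}|v_\sigma|$, the terms at $t_1,t_2$ contribute at most $C\ep$. By~\eqref{Abound} and Lemma~\ref{osc}, $A_\sigma$ contributes at most $C\ep^{2/3}$. Since $w_s\le Cr^{1/3}$, we conclude that $\|w_s\|_3^3\le C\ep^{2/3}$. With~\eqref{telescope} this gives the preliminary bound
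\begin{equation}\label{prelim}
\omega(\ep)\le C\ep^{2/9}.
\end{equation}

\step{The weighted estimate.} To reach the exponent $1/3$ we use the weight $W=r^{-1/3}w_s=r^{\theta-1/3}|\zeta|$ and a frame that moves with a coarser velocity. Let $R\ge2$, $L=R\ep$, $s'=s-s_0$ and $\mathcal L=\partial_t+\tilde u_L\cdot\nabla$. Only constants written $C_R$ depend on $R$. The letter $c$ now denotes a vector that is held constant in convolutions and derivatives, and is set equal to $\tilde u_L(t,x)$ afterwards. By~\eqref{vel} and $\eta_s\le C_R\chi^L$, estimate~\eqref{gauss} holds for this $c$ and $\sigma=s$, with right hand side $C_Rr^{1-j/q-\kappa}U_L^j$. We also have, by Jensen's inequality,
\begin{equation}\label{jensen2}
\eta_{s-\sigma}*(\rho_\sigma|v_\sigma-c|^j)\le\int\eta_s\,\rho|u-c|^j\qquad(j\ge1).
\end{equation}
Define
\[
J=\I[n_\sigma]-s'(\Div m_s-\tilde u_L\cdot\nabla r)=-\I[(v_\sigma-c)\cdot\nabla\rho_\sigma].
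\]
We compute $\mathcal LJ$ from the first expression, using~\eqref{virial}, \eqref{reg}, and
\[
(\partial_t+c\cdot\nabla)(m-c\rho)=-\Div(\rho(u-c)^{\otimes2})-\nabla p(\rho).
\]
The terms $s'\Delta p_s$ cancel, and we are left with
\begin{equation}\label{identity}
\I[\nabla p_\sigma\cdot\nabla\log\rho_\sigma]=\mathcal LJ+\mathcal R+s'\,\nabla r\cdot\nabla p(\rho)^L/\rho^L,
\end{equation}
where
\[
\mathcal R=\I[A_\sigma]+\Div\I[n_\sigma(v_\sigma-c)]-s'\Div\Div\big(\eta_s*(\rho(u-c)^{\otimes2})\big)+s'\,\nabla r\cdot\Div\tilde\Pi_L/\rho^L.
\]
Multiply~\eqref{identity} by $W$ and integrate over $\Omega'$. By~\eqref{coercive} and~\eqref{pinsker}, the lower limit of the left hand side as $s_0\to0$ is at least $C^{-1}\|w_s\|_3^3$. We estimate the three terms on the right uniformly in $s_0$.

\step{The term $\mathcal R$.} By H\"older's inequality, \eqref{Abound}, \eqref{jensen2} and~\eqref{gauss},
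\begin{align*}
r^{-1/3}|\I[A_\sigma]|&\le C\int_0^s\sigma^{-1}\big(\eta_{s-\sigma}*U_{\sqrt\sigma}^3\big)^{2/3}d\sigma,\\
r^{-1/3}|\Div\I[n_\sigma(v_\sigma-c)]|&\le C_RU_L\int_0^s\frac{(\eta'_{s-\sigma}*U_{\sqrt\sigma}^3)^{1/3}}{\sqrt{\sigma(s-\sigma)}}\,d\sigma,
\end{align*}
where $\eta'_\tau(y)=(|y|/\sqrt\tau)^3\eta_\tau(y)$. The other two terms of $\mathcal R$ are at most $C_Rr^{1/3}U_L^2$, by~\eqref{gauss}, \eqref{vel} and $r\le C_R\rho^L$. Lemma~\ref{osc} now gives $\|r^{-1/3}\mathcal R\|_{3/2}\le C_R\ep^{2/3}$. Hence $\int W|\mathcal R|\le C_R\,\omega(\ep)\ep^{2/3}$.

\step{The term $\mathcal LJ$.} Since $(\partial_\sigma-\Delta)(\rho_\sigma\log\rho_\sigma)=-|\nabla\rho_\sigma|^2/\rho_\sigma$, Jensen's inequality gives $\I[|\nabla\rho_\sigma|^2/\rho_\sigma]\le H$. The second expression for $J$ and~\eqref{jensen2} then yield
\[
J^2\le sH\int\eta_s\,\rho|u-c|^2.
\]
In particular $|WJ|^2\le C_R\,s\,(\rho|u|^2)^L$, because $W$ and $H$ are bounded. Thus an integration by parts produces boundary terms at $t_1,t_2$ of size at most $C_R\ep$, and the integral of $-J(\mathcal LW+W\Div\tilde u_L)$.

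We have $\rho\log(\rho/r)-\rho+r\le Cr^{-\kappa}|\rho-r|^2/\max\{\rho,r\}$, so~\eqref{dens} gives $r^{\gamma-1}H\le Cr^{1/3-\kappa}V_\ep^2$. As $\theta-1/3=(\gamma-1)/2$, it follows that
\[
r^{\theta-1/3}|J|\le C_R\,\ep\,r^{2/3-1/q-\kappa}V_\ep U_L.
\]
The mass equation reads $(\partial_t+c\cdot\nabla)\rho=-\Div(\rho(u-c))$. With~\eqref{gauss} it gives $|\mathcal Lr|+|\mathcal L(r\zeta)|\le C_R\ep^{-1}r^{1-1/q-\kappa}U_L$. Using also~\eqref{vel},
\[
|\mathcal LW|+W|\Div\tilde u_L|\le C_R\,\ep^{-1}r^{\theta-1/3}\,r^{-1/q-\kappa}U_L.
\]
Since $2/3-2/q>0$, the integrand is at most $C_RV_\ep U_L^2$. Therefore
\[
\Big|\int W\mathcal LJ\Big|\le C_R\big(\omega(\ep)\ep^{2/3}+\ep\big).
\]

\step{The pressure term.} We have $|p(a)-p(b)|\le C\max\{a,b\}^{1/3}(b^\theta+|a^\theta-b^\theta|)|a^\theta-b^\theta|$. Hence, by~\eqref{dens},
\[
L|\nabla p(\rho)^L|\le C\int\chi^L|p(\rho)-p(\rho^L(x))|\le C(\rho^L)^{1/3}\big((\rho^L)^\theta V_L+V_L^2\big).
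\]
Moreover, $\ep W|\nabla r|\le Cr^{2/3}|\zeta|w_{2s}$ by~\eqref{wcontrols}. Let $Y=(r/\rho^L)^{1/3}$. Distinguishing the cases $r\le\rho^L$ and $r>\rho^L$, and using $\theta\ge1/3$ in the second, we see that $Y(\rho^L)^\theta|\zeta|\le w_s+C|(\rho^L)^\theta-r^\theta|$. Consequently
\[
sW|\nabla r|\,|\nabla p(\rho)^L|/\rho^L\le CR^{-1}w_{2s}\,YV_L\,\big(w_s+|(\rho^L)^\theta-r^\theta|+YV_L\big).
\]
The function $g=V_L^3/\rho^L$ satisfies $g(x)\le e^{3|x-y|/L}g(y)$. As $\ep\le L$, this implies $\eta_s*g\le Cg\le C\chi^L*g$, and so
\[
\|YV_L\|_3^3=\int_{\Omega'}\rho\,(\eta_s*g)\le C\int_{\Omega'}\rho^Lg=C\|V_L\|_3^3.
\]
In view of~\eqref{dens}, the pressure term contributes at most $CR^{-1}\omega(\ep)\omega(R\ep)^2$.

\step{Regularity of the density.} We have shown that, for $\ep\le1$,
\[
\|w_s\|_3^3\le CR^{-1}\omega(\ep)\omega(R\ep)^2+C_R\big(\omega(\ep)\ep^{2/3}+\ep\big).
\]
For $\tau>0$ let $g_\tau(\ep)=\ep^{1/3}+\tau\ep^{2/9}$. By~\eqref{prelim}, $K=\sup_{\ep>0}\omega(\ep)/g_\tau(\ep)$ is finite. Since $g_\tau(R\ep)\le R^{1/3}g_\tau(\ep)$ and $\omega$ is bounded, the last estimate and~\eqref{telescope} give
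\[
K^3\le CR^{-1/3}K^3+C_R(K+1),
\]
with constants independent of $\tau$. Choosing $R$ large and letting $\tau\to0$ proves $\omega(\ep)\le C\ep^{1/3}$.

\step{Energy balance.} Let $E_\ep=\frac12\rho^\ep|\tilde u_\ep|^2+P(\rho^\ep)$. From~\eqref{reg},
\begin{equation}\label{flux}
\begin{aligned}
\partial_tE_\ep&+\Div\big[(E_\ep+p(\rho)^\ep)\tilde u_\ep+\tilde\Pi_\ep\tilde u_\ep\big]\\
&=\tilde\Pi_\ep:\nabla\tilde u_\ep+\big(p(\rho)^\ep-p(\rho^\ep)\big)\Div\tilde u_\ep=:-D_\ep.
\end{aligned}
\end{equation}
We have $\rho^\ep|\tilde u_\ep|^3+|\tilde\Pi_\ep||\tilde u_\ep|\le C(\rho|u|^3)^\ep$ and $|P(\rho^\ep)|+p(\rho)^\ep\le C(\rho^\ep)^{1/3}$. So the energy and the flux in~\eqref{flux} are equi-integrable and converge almost everywhere, also on the vacuum set. Hence $D_\ep\to D$ in distributions.

Set $b_\ep=\ep(\rho^\ep)^{1/3}|\nabla\tilde u_\ep|$. Interpolating between the two bounds in~\eqref{vel}, we obtain
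\begin{equation}\label{b}
b_\ep\le CO_\ep^\beta U_\ep^{1-\beta},\qquad \beta=\frac{1/3-1/q}{1-1/q}\in(0,1).
\end{equation}
Assumption~\eqref{pressure} implies $|p(a)-p(b)-p'(b)(a-b)|\le C\max\{a,b\}^{\gamma-2}|a-b|^2$. Thus \eqref{dens} and~\eqref{vel} give $|D_\ep|\le C\ep^{-1}b_\ep(U_\ep^2+V_\ep^2)$. It follows that $D$ is a measure on $\Omega'$, and that
\begin{equation}\label{Dbound}
|D|(A)\le C\liminf_{\ep\to0}\ep^{-1/3}\|b_\ep\|_{L^3(A)}\quad\text{for open }A\subset\Omega'.
\end{equation}
Under the last hypothesis of the theorem, $\|O_\ep\|_3=o(\ep^{1/3})$. Then $D=0$ by~\eqref{b} and~\eqref{Dbound}.
\end{proof}

If $u$ is bounded, the constants above do not depend on $t_1,t_2$. In that case $D$ is finite and~\eqref{Dbound} holds on all of $\Omega$.

\section{Energy Balance in the Presence of Shocks}

We call $z_0=(t_0,x_0)\in\Omega$ a \emph{shock point} if, as $r\to0$, the functions $(\rho,u)(z_0+r\,\cdot)$ converge in $L^1_{loc}(\R^{1+d})$ to a function with constant values $(\rho^\pm,u^\pm)$ on $\{\pm(x\cdot\nu-\sigma t)>0\}$. Here $|\nu|=1$, $\sigma\in\R$, $\rho^\pm>0$ and $\rho^+\ne\rho^-$. Let $\Sh$ be the set of shock points. We write $[u]=u^+-u^-$, and similarly for other quantities. Define
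\[
\Lambda(\rho^-,\rho^+)=\frac{p(\rho^+)+p(\rho^-)}2-\frac{\rho^+\rho^-}{\rho^+-\rho^-}\int_{\rho^-}^{\rho^+}\frac{p(r)}{r^2}\,dr.
\]
The second term is the mean of the strictly convex function $\tau\mapsto p(1/\tau)$ between $1/\rho^-$ and $1/\rho^+$. Hence $\Lambda>0$.

\begin{theorem}\label{main}
Let $p$ satisfy~\eqref{pressure}, and let $(\rho,u)$ solve~\eqref{euler} in the sense of distributions, with $0\le\rho\le\overline\rho$. Assume that $u\in L^\infty(\Omega)$ satisfies~\eqref{H}. Then $\Sh$ is countably $\Hh^d$-rectifiable, $D$ is a finite measure, and
\begin{equation}\label{formula}
\partial_tE+\Div\big[(E+p(\rho))u\big]=\frac{([u]\cdot\nu)\,\Lambda(\rho^-,\rho^+)}{\sqrt{1+\sigma^2}}\ \Hh^d\res\Sh.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $(\rho,u)$ be a bounded weak solution of~\eqref{euler}.
\begin{enumerate}
\item Assume~\eqref{H}. Then $D=0$ if and only if $\Hh^d(\Sh)=0$, and $D\ge0$ if and only if $[u]\cdot\nu<0$ at $\Hh^d$-almost every shock point.
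\item Assume~\eqref{H}. If for a.e.\ $t$ at least one of $\rho(t)$ and $u(t)$ is continuous, then $D=0$.
\item If $\|(\delta_hu)_+\|_3\le C|h|^\alpha$ for some $\alpha>1/3$, then~\eqref{formula} holds and $D\ge0$. The same bound on $(\delta_hu)_-$ instead gives~\eqref{formula} and $D\le0$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item By Proposition~\ref{examples}(1) and~\eqref{overshoot}, the theorem applies whenever
\[
\big\|\min\{|\delta_hu|,|\delta_{-h}u|\}\big\|_3\le C|h|^\alpha\quad\text{for some }\alpha>1/3.
\]
The threshold $1/3$ cannot be lowered. For $d=3$, smooth $p$ with $p'>0$, and any $\alpha<1/3$, \cite[Theorem 1.2]{MQ} provides a nonconstant $C^\alpha$ solution that equals a constant state at rest outside a bounded time interval. It has no shocks, and by strict convexity of $P$ its total energy is not constant.
\item For pressure laws satisfying~\eqref{pressure}, our results contain the criterion~\eqref{old} whenever $\alpha>1/3$. For bounded solutions with $\rho$ bounded away from zero they contain it for all exponents, since then $u\in\B^{\max\{\alpha,\beta\}}$. Proposition~\ref{examples}(2) and Corollary~\ref{cor}(2) also contain \cite[Theorem 4.3]{FGSW} for these laws, with no regularity of $\rho$.
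\item The results of~\cite{FGSW} allow pressure laws outside~\eqref{pressure}, and exponents $\alpha\le1/3<\beta$ in the presence of vacuum. We do not improve them in those cases. We also leave open whether Theorem~\ref{main} holds for unbounded velocities.
\end{enumerate}
\end{remark}

\subsection{Proof of Theorem~\ref{main}}
By Proposition~\ref{embedding} and Theorem~\ref{density}, $D$ is a finite measure. Balls are now taken in space-time. We write $\lambda=\lambda_1$ and $\Theta^*(\mu,z)=\limsup_{r\to0}r^{-d}\mu(B_r(z))$. We use the following standard facts about a Radon measure $\pi\ge0$ on $\R^{1+d}$.
\begin{enumerate}
\item[(F1)] On $\{\Theta^*(\pi,\cdot)<\infty\}$ we have $\pi\ll\Hh^d$, and on $\{\Theta^*(\pi,\cdot)>0\}$ we have $\Hh^d\ll\pi$ \cite[Theorem 2.56]{AFP}.
\item[(F2)] If $\pi$ is absolutely continuous with respect to Lebesgue measure, then $\Theta^*(\pi,\cdot)=0$ $\Hh^d$-a.e.\ \cite[Section 2.4.3]{EG}.
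\item[(F3)] (Marstrand--Mattila) Suppose that at $\pi$-a.e.\ point the lower $d$-density is positive, the upper one is finite, and every tangent measure is a multiple of $\Hh^d$ on a linear hyperplane. Then $\pi$ is $d$-rectifiable \cite[Theorem 5.1]{DL}.
\end{enumerate}

\step{Two-state solutions.} Consider a solution with constant states $(\rho^\pm,u^\pm)$, $\rho^\pm>0$, separated by the hyperplane $\{x\cdot\nu=a+\sigma t\}$. The Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
j=\rho^\pm(u^\pm\cdot\nu-\sigma),\qquad j[u]+[p]\nu=0.
\end{equation}
They give $[u]\cdot\nu=j[1/\rho]$ and
\[
\big[E(u\cdot\nu-\sigma)+pu\cdot\nu\big]=j[P/\rho]+\tfrac12\big(p(\rho^+)+p(\rho^-)\big)[u]\cdot\nu.
\]
If $\rho^+=\rho^-$, this vanishes and so does the defect. Otherwise $j\ne0$, the jump $[u]$ is a nonzero multiple of $\nu$, and the right hand side equals $([u]\cdot\nu)\Lambda$. So~\eqref{formula} holds for such a solution. In this case $j^2=\rho^+\rho^-[p]/[\rho]$, and evaluating~\eqref{RH} on the denser side shows
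\begin{equation}\label{speed}
|\sigma|\le\max|u^\pm|+\sqrt{p'(\overline\rho)}.
\end{equation}

\step{Concentration.} We claim that $|D|$ vanishes on $\{\Theta^*(\mu+\lambda,\cdot)=0\}$. By Egorov's theorem it suffices to show $|D|(K)=0$ for a compact set $K$ on which $r^{-d}(\mu+\lambda)(B_r(z))\to0$ uniformly. Let $K_\ell$ be the open space-time $\ell$-neighbourhood of $K$, and let $\ep$ be dyadic.

First we show that, for each fixed $R$,
\begin{equation}\label{bsmall}
\sup_{K_{4R\ep}}b_\ep\to0\quad\text{as }\ep\to0.
\end{equation}
By~\eqref{Fmu} and the second inequality in~\eqref{scales}, for each fixed dyadic $R'$ the mean of $F_{R'\ep}^3$ over $B_\ep(z)$ tends to zero uniformly in $z\in K_{4R\ep}$. By Lemma~\ref{korn} and the boundedness of $u$, so does the mean of $O_\ep$. Next, \eqref{kernel}, \eqref{reg} and $p(\rho)\le C\rho$ give $|\nabla^i\tilde u_\ep|\le C\ep^{-i}$ and $|\partial_t\nabla\tilde u_\ep|\le C\ep^{-2}$. Hence $b_\ep^3=\rho^\ep|\ep\nabla\tilde u_\ep|^3$ has Lipschitz constant at most $C/\ep$ in $(t,x)$. By~\eqref{vel} it is also bounded by $CO_\ep$. This proves~\eqref{bsmall}.

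Now fix $\tau>0$. By~\eqref{b}, Young's inequality and Lemma~\ref{korn},
\[
b_\ep\le\tau U_\ep+C_\tau R^{-1}O_{R\ep}+\min\{C_{\tau,R}F_{R\ep},\,b_\ep\}.
\]
Choose a dyadic $R$ so large that the first two terms have $L^3$ norm at most $C\tau\ep^{1/3}$. On $K_{4R\ep}$ the last term has norm $o(\ep^{1/3})$, by~\eqref{bsmall} and~\eqref{small}. On the rest of $K_\ell$, for small fixed $\ell$ and $\ep\to0$, we use~\eqref{Fmu} and~\eqref{scales}:
\[
\|F_{R\ep}\|^3_{L^3(K_\ell\setminus K_{4R\ep})}\le CR\ep\big(\mu(K_{2\ell}\setminus K)+\lambda_{2R\ep}(\Omega)\big).
\]
Thus~\eqref{Dbound} gives $|D|(K)\le C\tau+C_{\tau,R}\,\mu(K_{2\ell}\setminus K)^{1/3}$. Letting $\ell\to0$ and then $\tau\to0$ proves the claim.

Since $D$ is the divergence of a bounded field, $|D(B_r)|\le Cr^d$. By Besicovitch's differentiation theorem, $\Theta^*(|D|,\cdot)\le C$ holds $|D|$-a.e., and so $|D|\ll\Hh^d$ by (F1). The claim and (F2) now show that $|D|$-a.e.\ point $z_0$ satisfies
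\begin{equation}\label{good}
\Theta^*(\lambda,z_0)=0,\qquad 0<\Theta^*(\mu,z_0)<\infty.
\end{equation}
The upper bound follows from the first inequality in~\eqref{scales}, because the density of $\mu_\ep$ is at most $C/\ep$. By (F1) again, $D=g\mu$ for some $g\in L^1(\mu)$. Write also $\mu^\Phi=g^\Phi\mu$.

We call $z_0$ \emph{good} if~\eqref{good} holds, if $z_0$ is a $\mu$-Lebesgue point of $g$ and of all $g^\Phi$ with $\Phi\in\mathcal F$, and if $g(z_0)\ne0$. Then $|D|$-a.e.\ point is good.

\step{Blow-up of the velocity.} Fix a good point $z_0$ and dyadic $r_n\to0$. Let $(\rho_n,u_n)=(\rho,u)(z_0+r_n\,\cdot)$ and $m_n=\rho_nu_n$. The measures $\mu^\Phi$ and $D$ associated with this solution are the rescalings $r_n^{-d}\mu^\Phi(z_0+r_n\,\cdot)$ and $r_n^{-d}D(z_0+r_n\,\cdot)$. We pass to subsequences without further mention.

By the equations and the Arzel\`a--Ascoli theorem, $(\rho_n,m_n)(t)$ converges weakly-$*$ for every $t$ to a weakly-$*$ continuous limit $(\rho_\infty,m_\infty)(t)$. Since $z_0$ is good, for each $R$, each $\Phi\in\mathcal F$ and each $\phi\in C^1_c(\R^d)$ the quantities
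\[
\lambda_R[u_n(t)](B_R)\qquad\text{and}\qquad\mu^\Phi[u_n(t)](\phi)-g^\Phi(z_0)\,\mu[u_n(t)](\phi)
\]
tend to zero in $L^1_{loc}(dt)$. We may assume they do so for a.e.\ $t$, for all $R$ and $\Phi$, and for a countable dense set of $\phi$. For such $t$, Lemma~\ref{rigidity} shows that $u_n(t)$ is precompact in $L^1_{loc}$. Every limit point $v$ is a constant or a planar jump, and it satisfies $\mu^\Phi[v]=g^\Phi(z_0)\mu[v]$. By the observation following~\eqref{planar}, all planar jumps that occur are translates of a single one. Its data $u^\pm,\nu$ depend only on $z_0$.

Let $\mathcal V$ consist of these translates and the constants of modulus at most $\|u\|_\infty$. For a.e.\ $t$ and each limit point $v\in\mathcal V$ of $u_n(t)$ we have
\begin{equation}\label{form}
m_\infty(t)=\rho_\infty(t)\,v.
\end{equation}
As $\mathcal V$ is compact in $L^1_{loc}$, weak continuity shows that for \emph{every} $t$ the identity~\eqref{form} holds with some $v\in\mathcal V$. Put $u_\infty=m_\infty/\rho_\infty$ on $\{\rho_\infty>0\}$ and $u_\infty=0$ elsewhere. By~\eqref{form}, $\rho_n(t)|v-u_\infty(t)|\rightharpoonup0$ for each limit point $v$. Hence $\rho_n|u_n-u_\infty|\to0$ in $L^1_{loc}$ at a.e.\ time, and therefore in space-time.

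\step{Blow-up of the density.} We use Tartar's theorem~\cite{Ta}: if $y_n\rightharpoonup y$ weakly-$*$ in $L^\infty$, the $y_n$ solve a first order linear system with constant coefficients, and a quadratic form $\mathcal Q$ is nonnegative on the wave cone of the system, then every weak limit of $\mathcal Q(y_n-y)$ is nonnegative.

Fix $c\in\R^d$. The variables $(\varrho,w,A,\pi)=(\rho_n,\rho_n(u_n-c),\rho_n(u_n-c)^{\otimes2},p(\rho_n))$ satisfy
\[
(\partial_t+c\cdot\nabla)\varrho+\Div w=0,\qquad(\partial_t+c\cdot\nabla)w+\Div A+\nabla\pi=0.
\]
On the wave cone, either $\varrho=0$ or $\varrho\pi=(\xi\cdot w)^2-\varrho\,\xi\cdot A\xi$ for a unit vector $\xi$. So we may take $\mathcal Q=|w|^2+\tau\varrho^2+\tau^{-1}|A|^2-\varrho\pi$ with any $\tau>0$. It follows that the weak limit of $(\rho_n-\rho_\infty)(p(\rho_n)-p(\rho_\infty))$ is at most
\[
C\big(|u_\infty-c|^2+\tau+\tau^{-1}|u_\infty-c|^4\big)\quad\text{a.e.}
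\]
This holds simultaneously for all rational $c$ and $\tau$, so the weak limit is zero. Since $p$ is strictly increasing, $\rho_n\to\rho_\infty$ in $L^1_{loc}$.

Thus $(\rho_\infty,u_\infty)$ solves~\eqref{euler} on $\R^{1+d}$, and its defect $D_\infty$ is the limit of the rescaled defects. Since $z_0$ is good, the rescalings of $\mu$ converge to
\begin{equation}\label{muinfty}
\mu_\infty=D_\infty/g(z_0).
\end{equation}

\step{Classification of the limits.} Let $I$ be the open set of times at which $m_\infty(t)$ is not of the form $\rho_\infty(t)c$ with a constant $c$.

Suppose $I=\emptyset$. As $|\partial_t\rho_\infty^\ep|\le C\ep^{-1}\rho_\infty^\ep$, either $\rho_\infty\equiv0$ or $\rho_\infty^\ep>0$ everywhere. In the second case~\eqref{flux} applies with $\nabla\tilde u_\ep=0$. In both cases $D_\infty=0$, and so $\mu_\infty=0$.

Otherwise let $I_0$ be a component of $I$. For $t\in I_0$, \eqref{form} gives
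\[
\rho_\infty=\rho_++\rho_-,\qquad m_\infty=\rho_+u^++\rho_-u^-,
\]
where $\rho_\pm(t)\ge0$ are nonzero and separated by a hyperplane with normal $\nu$. They are linear functions of $(\rho_\infty,m_\infty)$ and hence weakly continuous in $t$. Let $a_-(t)$ be the supremum of $x\cdot\nu$ on the support of $\rho_-(t)$, and $a_+(t)$ its infimum on the support of $\rho_+(t)$. Then $a_-\le a_+$, the function $a_-$ is lower semicontinuous, and $a_+$ is upper semicontinuous.

On the connected open set $\{t\in I_0,\ x\cdot\nu<a_-(t)\}$ we have $m_\infty=\rho_\infty u^-$. There the equations give $\nabla p(\rho_\infty)=0$, hence $\nabla\rho_\infty=0$, hence $\partial_t\rho_\infty=0$. So $\rho_\infty$ equals a constant $\rho^->0$ on this set. In the same way it equals a constant $\rho^+>0$ where $x\cdot\nu>a_+(t)$. Weak continuity now forces $a_\pm$ to be continuous. If $a_-<a_+$ on a time interval, the same argument shows that $\rho_\infty$ is constant there on all of $\{x\cdot\nu<a_+(t)\}$. This is impossible, since it takes the values $\rho^-$ and $0$.

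Therefore $a_-=a_+$. The equations determine the derivative of this function from the constant states, so it equals $a+\sigma t$ for some $a,\sigma$. By weak continuity any finite endpoint of $I_0$ would belong to $I$. Hence $I_0=\R$, and the limit is a two-state solution. As $\rho^\pm>0$, we have $u_n\to u_\infty$ in $L^1_{loc}$. By~\eqref{rate} and~\eqref{planar},
\begin{equation}\label{flat}
\mu_\infty=\frac{c_0}{\sqrt{1+\sigma^2}}\,\Hh^d\res\{x\cdot\nu=a+\sigma t\},
\end{equation}
where $c_0>0$ depends only on $z_0$. By~\eqref{muinfty}, $D_\infty\neq0$. Consequently $\rho^+\ne\rho^-$ and~\eqref{speed} holds.

An arbitrary sequence of radii differs from a dyadic one by factors in $[1,2]$. So every blow-up at $z_0$ either has $\mu_\infty=0$, or is a shock with data $u^\pm,\nu$ for which~\eqref{flat} holds.

\step{Rectifiability.} Let $\psi(r)=r^{-d}\int(1-|z-z_0|/r)_+\,d\mu$, and let $\psi_\infty$ be the corresponding function for a limit $\mu_\infty$, centred at the origin. Then $\psi$ is continuous, $r^d\psi(r)$ is nondecreasing, and $\psi(\ell r_n)\to\psi_\infty(\ell)$ for all $\ell>0$. By~\eqref{flat} and~\eqref{speed} there is $c_1>0$, depending only on $z_0$, such that
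\[
\lim_{\ell\to\infty}\psi_\infty(\ell)\ge2c_1\quad\text{whenever }\mu_\infty\ne0.
\]
By~\eqref{good} a nonzero limit exists, so $\limsup_{r\to0}\psi(r)\ge2c_1$.

Suppose $\psi(r_n')\to0$ for some $r_n'\to0$. Let $r_n$ be the largest radius below $r_n'$ with $\psi(r_n)=c_1$. Then $r_n'/r_n\to\infty$. A limit along $r_n$ therefore has $\psi_\infty(1)=c_1$ and $\psi_\infty\le c_1$ on $[1,\infty)$, a contradiction. Hence $\liminf_{r\to0}\psi(r)>0$.

It follows that every limit is nonzero and that $\psi_\infty$ is bounded away from zero, which forces $a=0$ in~\eqref{flat}. The rescalings of $|D|$ converge to $|g(z_0)|\mu_\infty$, so (F3) applies to $|D|$. Thus $D=\vartheta\,\Hh^d\res\Sigma$, where $\vartheta\ne0$ and $\Sigma$ is covered by countably many $C^1$ hypersurfaces $\Gamma$. At $\Hh^d$-a.e.\ $z_0\in\Sigma\cap\Gamma$, the rescalings of $D$ converge to $\vartheta(z_0)\Hh^d\res T_{z_0}\Gamma$.

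\step{Identification of the defect.} At such a point the tangent plane fixes $\sigma$, and $u^\pm,\nu$ are already fixed. It remains to determine $\rho^\pm$. Locally, $\Gamma$ bounds an open set $G$. The field $(\rho,m)$ is bounded and divergence-free in $(t,x)$. Mollifying it and applying the Gauss--Green formula shows that, locally,
\[
\Div_{t,x}\big((\rho,m)1_G\big)=k\,\Hh^d\res\Gamma\quad\text{with }k\in L^\infty(\Gamma).
\]
At a Lebesgue point $z_0$ of $k$, rescaling this identity gives $|j|=|k(z_0)|\sqrt{1+\sigma^2}$ for every blow-up limit. By~\eqref{RH}, $\rho^\pm=|j|/|u^\pm\cdot\nu-\sigma|$ is then determined as well.

The blow-up is thus unique at $\Hh^d$-a.e.\ point of $\Sigma$. Each such point belongs to $\Sh$, and the computation for two-state solutions gives $\vartheta=-([u]\cdot\nu)\Lambda/\sqrt{1+\sigma^2}$. Conversely, at any point of $\Sh$ the rescalings of $D$ have a nonzero limit, so that $\Theta^*(|D|,\cdot)>0$ there. By (F1), $\Hh^d(\Sh\setminus\Sigma)=0$. This proves the theorem. \qed

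\subsection{Proof of Corollary~\ref{cor}}
Part (1) follows from~\eqref{formula}, since $\Lambda>0$ and $[u]\cdot\nu\ne0$ on $\Sh$.

For (2), Egorov's theorem shows that almost all of $(0,T)$ is covered by countably many sets on each of which either $\rho(t)$ or $u(t)$ is equicontinuous. Since $D\ll\mu=dt\otimes\mu[u(t)]$, for $|D|$-a.e.\ $(t_0,x_0)$ the time $t_0$ is a density point of one of these sets. At such a point, any strong blow-up limit of $\rho$ or of $u$, respectively, is independent of $x$. So it is not a shock point, and $D=0$.

In (3), condition~\eqref{H} holds by Proposition~\ref{examples}(1) and~\eqref{overshoot}. The function
\[
\int_{|h|<1}(\delta_hu)_+^3\,|h|^{-d-1}\,dh
\]
is integrable on $\Omega$. By (F2) and Fatou's lemma, the blow-up at $\Hh^d$-a.e.\ shock point satisfies $\delta_hu_\infty\le0$. Hence $[u]\cdot\nu<0$ there, and $D\ge0$. The argument for the negative part is the same. \qed

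\end{document}
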